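\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\II}{{\rm II}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sS}{\mathsf S}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\bh}{\mathbf h}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\br}{\mathbf r}
\newcommand{\bs}{\mathbf s}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\by}{\mathbf y}
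\newcommand{\HA}{$(\mathcal H_A)$}
\newcommand{\HP}{$(\mathcal H_P)$}
\newcommand{\HS}{$(\mathcal H_S)$}
\title{Vanishing viscosity limit for strictly hyperbolic systems in 1-d\\ with non-commuting or physical viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study viscous approximations of strictly hyperbolic $n\times n$ systems for data with small total variation. We prove BV bounds and $L^1$ stability, uniformly in time and in the viscosity, for every viscosity matrix that is strictly stable in the sense of Majda and Pego. No Temple structure and no commutation with the drift matrix is required. For data mollified at the viscous scale, the estimates also hold for symmetrizable hyperbolic--parabolic systems, including the Navier--Stokes--Fourier equations. In both cases the whole family converges to a Lipschitz semigroup. For conservative parabolic systems and for ideal gases, the limit is the semigroup of Bianchini and Bressan.
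\end{abstract}

\section{Introduction}
We consider the viscous system
\begin{equation}\label{eq:eps}
u_t+A(u)u_x=\e\big(B(u)u_{xx}+Q(u)(u_x,u_x)\big)\qquad\text{for }t>0,\ x\in\R,
\end{equation}
as an approximation of $u_t+A(u)u_x=0$. The unknown $u=(u^{\rm I},u^\II)\in\R^{n-m}\times\R^m$ takes values in an open set $\mathcal U$ on which $A,B,Q$ are smooth. The viscosity matrix is $B={\rm diag}(0,b)$, with $b$ of size $m\times m$. The bilinear map $Q(u)(a,h)$ takes values in the second block and depends on $a$ only through $a^\II$. We write $h\bullet g$ for the derivative of $g$ in the direction $h$. We always assume the first of the following conditions, together with one of the other two.
\begin{description}
\item[\HA] The matrix $A(u)$ has $n$ distinct real eigenvalues.
\item[\HP] We have $m=n$ and $Q(a,h)=(h\bullet B)a$, so that the right side of \eqref{eq:eps} is $\e(B(u)u_x)_x$. For all $\xi\in\R$, the eigenvalues of ${\rm i}\xi A(u)+\xi^2B(u)$ have real part at least $c\xi^2$, with $c>0$ locally uniform in $u$.
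\item[\HS] There is a smooth, block diagonal, symmetric positive definite matrix $A_0(u)$ such that $A_0A$ is symmetric and $A_0^\II b$ has positive definite symmetric part. No eigenvector of $A(u)$ lies in the kernel of $B(u)$.
\end{description}
Condition \HP\ is the strict stability of Majda and Pego \cite{MP}. Condition \HS\ describes the systems of Kawashima and Shizuta \cite{Ka,SK}, and allows $B$ to be singular.

Global solutions of strictly hyperbolic conservation laws with small total variation go back to Glimm \cite{Gl}. For $B=I$, Bianchini and Bressan proved uniform BV bounds, stability and convergence, first for Temple systems \cite{BB0} and then in general \cite{BB}. The extension to other viscosity matrices is posed as an open problem in \cite{BB} and \cite{Br}. Haspot and Jana \cite{HJ1} obtained these three properties for Temple systems with $AB=BA$. They then proved the BV bound for triangular systems \cite{HJ2}, and for general $n\times n$ systems \cite{HJ3}, where convergence is also shown in the conservative case. All three papers assume that $B$ is invertible and commutes with $A$.

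For the barotropic Navier--Stokes equations, the inviscid limit has been obtained by compensated compactness \cite{CP} and, for small BV data, by relative entropy \cite{CKV,MV}. These arguments do not give BV bounds uniform in the viscosity, and such bounds are described as unavailable in \cite{MV}. Here we remove the commutation assumption and also treat singular $B$.

The results are stated in the next two subsections, and Section \ref{sec:outline} explains the method. Section \ref{sec:par} contains linear estimates. The wave decomposition is built in Section \ref{sec:dec} and its interactions are estimated in Section \ref{sec:int}. Sections \ref{sec:BV}, \ref{sec:speed} and \ref{sec:limit} deal with BV bounds and stability, propagation speed, and the limit.

\subsection{Main result}
Fix a compact set $K\subset\mathcal U$. We consider data satisfying
\begin{equation}\label{eq:data}
TV(\bar u)\le\delta_0\quad\text{and}\quad\bar u(-\infty)\in K.
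\end{equation}

\begin{theorem}\label{thm:P}
Assume \HA\ and \HP. There exist $\delta_0,L>0$ such that, for every $\e>0$ and every $\bar u$ satisfying \eqref{eq:data}, the system \eqref{eq:eps} has a global solution $u^\e$ with initial value $\bar u$. It is unique in the class specified in Section \ref{sec:BV}. For all $t,s\ge0$,
\begin{align}
TV(u^\e(t))&\le L\,TV(\bar u),\label{eq:TV}\\
\|u^\e(t)-w^\e(t)\|_{L^1}&\le L\|\bar u-\bar w\|_{L^1},\label{eq:Lip}\\
\|u^\e(t)-u^\e(s)\|_{L^1}&\le L\big(|t-s|+\sqrt\e\,|\sqrt t-\sqrt s|\big),\label{eq:time}
\end{align}
where $w^\e$ is the solution for another datum $\bar w$ satisfying \eqref{eq:data}.
\end{theorem}

Fix $\phi\in C_c^\infty(\R)$ with $\phi\ge0$ and $\int\phi=1$, and set $\phi_\e=\e^{-1}\phi(\cdot/\e)$.

\begin{theorem}\label{thm:S}
Assume \HA\ and \HS. There exist $\delta_0,L>0$ such that, for every $\e>0$ and every $\bar u$ satisfying \eqref{eq:data}, the system \eqref{eq:eps} has a unique global classical solution $u^\e$ with bounded $u^\e_x,u^\e_{xx}$, relatively compact range in $\mathcal U$, and initial value $\bar u*\phi_\e$. The estimates \eqref{eq:TV} and \eqref{eq:Lip} hold, and
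\[
\|u^\e(t)-u^\e(s)\|_{L^1}\le L\big(|t-s|+\sqrt{\e|t-s|}\big).
\]
\end{theorem}

\begin{remark}\label{rem:1}\rm
\begin{enumerate}
\item If $B$ commutes with $A$ and has positive eigenvalues, its symbol satisfies \HP. So Theorem \ref{thm:P} contains the BV bounds of \cite{BB,HJ1,HJ3} for smooth coefficients.
\item Condition \HP\ is sharp up to the borderline case. For constant $A$ and $B$, the bound \eqref{eq:TV} forces the multipliers $e^{-t({\rm i}\xi A+\xi^2B)}$ to be bounded, so no eigenvalue can have negative real part.
\item In Lagrangian coordinates the Navier--Stokes--Fourier equations are
\[
V_t=w_x,\qquad w_t+p_x=\e\Big(\frac{\mu w_x}V\Big)_x,\qquad e_\theta\theta_t+\theta p_\theta w_x=\e\Big(\frac{k\theta_x}V\Big)_x+\e\frac{\mu w_x^2}V .
\]
Let $p,e,\mu,k$ be smooth functions of $(V,\theta)$, with $V,\theta,-p_V,e_\theta,\mu,k>0$. Then \HA\ and \HS\ hold with $u^{\rm I}=V$ and $A_0={\rm diag}(-p_V,1,e_\theta/\theta)$. The Eulerian form and the barotropic equations are covered in the same way.
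\item When $B$ is singular, we do not treat viscous solutions whose data have jumps. The particular mollification is not important: Proposition \ref{prop:global} covers all data that are smooth at scale $\e$.
\end{enumerate}
\end{remark}

\subsection{Uniqueness of the semigroup}
\begin{theorem}\label{thm:lim}
In the setting of either theorem, the following holds if $\delta_0$ is small enough.
\begin{description}
\item[$(\cS1)$] For every $t\ge0$, the whole family $u^\e(t)$ converges in $L^1_{loc}$ as $\e\to0$. We call the limit $\cS_t\bar u$.
\item[$(\cS2)$] We have $\cS_t\cS_s\bar u=\cS_{t+s}\bar u$, $TV(\cS_t\bar u)\le L\,TV(\bar u)$, and
\[
\|\cS_t\bar u-\cS_s\bar w\|_{L^1}\le L(\|\bar u-\bar w\|_{L^1}+|t-s|).
\]
\item[$(\cS3)$] If \HP\ holds and $A=Df$, then $\cS$ is the semigroup of \cite{BB}. In particular it does not depend on $B$.
\item[$(\cS4)$] Suppose that in some variables $U=U(u)$ the system reads $U_t+f(U)_x=\e(\tilde B(U)U_x)_x$, and that each field is genuinely nonlinear or linearly degenerate. Suppose that smooth solutions satisfy $\mathcal E(U)_t+\mathcal F(U)_x\le\e(\tilde b(U)\cdot U_x)_x$ for an entropy pair with $D^2\mathcal E>0$. Then $t\mapsto U(\cS_t\bar u)$ is a trajectory of the semigroup of \cite{BB}.
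\end{description}
\end{theorem}
By $(\cS4)$, the Navier--Stokes--Fourier solutions for an ideal gas converge to the small BV entropy solution of the full Euler system. For non-conservative systems we do not claim that $\cS$ is independent of $B$.

\section{Outline of proof}\label{sec:outline}
The rescaling $(t,x)\mapsto(t/\e,x/\e)$ preserves the total variation, so we take $\e=1$. Fix $u^*$ in a compact neighbourhood of $K$. A star denotes evaluation at $u^*$. Let $\lambda_1<\dots<\lambda_n$ be the eigenvalues of $A^*$, with dual bases $r_i,l_i$ of right and left eigenvectors. We have
\[
\mu_i:=l_iB^*r_i>0 .
\]
Under \HS\ this holds because $l_i$ is a positive multiple of $(A_0^*r_i)^T$. Under \HP\ it holds because the eigenvalues of the symbol are ${\rm i}\xi\lambda_i+\xi^2\mu_i+O(\xi^3)$.

Under \HP\ we also have
\begin{equation}\label{eq:symbol}
|e^{-t({\rm i}\xi A^*+\xi^2B^*)}|\le Ce^{-c\xi^2t}.
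\end{equation}
Indeed, the symbol is uniformly diagonalizable for small $\xi$. For the other $\xi$, the matrices $B^*+{\rm i}A^*/\xi$ form a bounded family with spectra in a half-plane $\{{\rm Re}\ge c\}$. The spectrum of $B^*$ lies there too. In this case $A_0$ denotes a constant symmetric positive matrix such that $A_0B^*$ has positive definite symmetric part.

Given a solution $u$, put $v=u_x$ and
\[
Th=A(u)h-Q(u)(u_x,h)-B(u)h_x,\qquad \cL=\pa_t+\pa_xT,\qquad Jh=(h,h^\II_x).
\]
The equation is $u_t=-Tv$. The derivative of $Th$ with respect to $u$ in the direction $a$ is
\[
\cB(a,h)=(a\bullet A)h-(a\bullet Q)(u_x,h)-Q(a_x,h)-(a\bullet B)h_x .
\]
This is a bilinear function of $Ja$ and $Jh$. The linearized equation $h_t+Th_x+\cB(h,v)=0$ can be written
\begin{equation}\label{eq:lin}
\cL h=\cB(v,h)-\cB(h,v),
\end{equation}
and $h=v$ is a solution. For any function $h$, the product rule gives
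\begin{equation}\label{eq:comm}
\cL Th-T\cL h=\cB(v,Th)-\cB(Tv,h).
\end{equation}

On a travelling wave of speed $\sigma$ one has $Tv=\sigma v$, and for $h=v$ the right sides of \eqref{eq:lin} and \eqref{eq:comm} vanish. We therefore treat them as interaction terms. Up to such terms, all the functions $\nu^{-k}(T-\lambda_i)^kh$ solve the same equation as $h$. We collect suitable substitutes for them in a sequence. On this sequence $T$ acts as the constant operator $\lambda_i+\nu\sS$, where $\sS$ is the shift, whether or not $A$ and $B$ commute.

This construction replaces the decomposition along travelling waves of \cite{BB,HJ3}. The length, area and transversal functionals that we apply to it are adapted from those of Bianchini and Bressan \cite{BB0,BB1,BB}.

\medskip\noindent\textbf{Standing assumption.} Until Proposition \ref{prop:main}, $u$ is a solution on $[0,t_*]$ with $u-u^*\in C([0,t_*];H^s)$ for all $s$, and
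\begin{equation}\label{eq:eta}
\|u(t)-u^*\|_{L^\infty}+\|v(t)\|_{H^8}\le\eta\qquad\text{for }0\le t\le t_*.
\end{equation}
By the equation, $u-u^*$ is $O(\eta)$ in $W^{4,\infty}$ of space-time. Except in Lemmas \ref{lem:energy} and \ref{lem:layer} we take $t_*\ge2$, and we extend $u$ to $t<0$ keeping this $W^{4,\infty}$ bound. The letter $h$ denotes a solution of \eqref{eq:lin} in $C([0,t_*];H^s)$ for all $s$, with $h(0)\in C_c^\infty$. We also assume $v(0)\in C_c^\infty$.

Small constants $\beta,\nu,\gamma,\eta$ are chosen in this order, with $\eta\le\nu^2$. Constants $C,c$ may depend on $\beta,\nu,\gamma$, while $C_1$ may depend on $\beta$ only. None depends on $\eta$, $t_*$ or the solution, and all are uniform in $u^*$.

For functions of $x$ we set
\[
|g|_1=\sum_{j\in\mathbb Z}\|g\|_{L^2(j,j+1)},\qquad\|g\|_*=|g|_1+\|g\|_{H^8}.
\]
Then $\|g\|_{L^1}\le|g|_1\le C\|g\|_{W^{1,1}}$ and $\|g\|_*\le C\|g\|_{W^{9,1}}$. On $\Omega=(-\infty,\tau)\times\R$, with $\tau\le t_*$, we use the norms
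\[
\|g\|_\cY=\sum_\square\|g\|_{L^2(\square\cap\Omega)},\qquad\|g\|_{L^2_{ul}}=\sup_\square\|g\|_{L^2(\square)},\qquad\|g\|_\cZ=\sup_\square\|g\|_{H^3(\square)}.
\]
The sum runs over the unit squares of the integer grid, and the suprema over all unit squares in $\Omega$. Translating the grid gives a uniformly equivalent norm. We have $\cY\subset L^1$, and $\cZ\subset W^{1,\infty}$ is an algebra.

\section{Parabolic estimates}\label{sec:par}
\begin{lemma}\label{lem:energy}
{\rm(a)} Suppose that $Jw\in L^2_{ul}$ and $|\cL w|\le C|Jw|$ on $(s,t)\times\R$. With $\omega=e^{-|x-x_0|}$,
\begin{equation}\label{eq:weighted}
\|\omega w(t)\|_{L^2}^2+\int_s^t\|\omega Jw\|_{L^2}^2\le Ce^{C(t-s)}\|\omega w(s)\|_{L^2}^2 .
\end{equation}
Consequently $|w(t)|_1+\|1_{(s,t)}Jw\|_\cY\le Ce^{C(t-s)}|w(s)|_1$. This applies to $h$. It also applies to $u-\tilde u$, for any solution $\tilde u$ with relatively compact range and bounded $\tilde u_x,\tilde u_{xx}$.

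{\rm(b)} We have $\|h(t)\|_{H^8}\le C\big(\|h(0)\|_{H^8}+\sup_{s\le t}\|h(s)\|_{L^1}\big)$.
\end{lemma}
\begin{proof}
(a) Multiply $\cL w$ by $\omega^2A_0w$ and integrate by parts. The viscosity gives $c\|\omega w_x^\II\|_{L^2}^2$. The term $A_0Aw_x\cdot w$ is handled by symmetry under \HS, and is absorbed by the viscosity under \HP. All other terms are bounded by $C\omega^2|w||Jw|$. Gronwall's lemma gives \eqref{eq:weighted}. Then take square roots and sum over $x_0\in\mathbb Z$. For $w=u-\tilde u$, subtracting the equations gives $|\cL w|\le C|Jw|$.

(b) Write \eqref{eq:lin} as $h_t+Ah_x-Bh_{xx}=-(h\bullet A)v+R$. Here $R$ lies in the second block and $\|R\|_{H^7}\le C\eta\|h\|_{H^8}$. Let $G=\sum_{k\le8}\int A_0\pa_x^kh\cdot\pa_x^kh$. Under \HP, the energy identity gives $G'+c\|h_x\|^2_{H^8}\le C\|h\|_{H^8}^2$. Under \HS, it gives $G'+c\|h^\II_x\|_{H^8}^2\le C\eta\|h\|^2_{H^8}$.

In the second case we add the compensating term of \cite{SK}. Use the basis $r_i$, normalized with respect to $A_0^*$, and let $\hat B$ be the symmetric part of $(l_iB^*r_j)_{ij}$. Define a skew matrix by $\Gamma_{ij}=2\hat B_{ij}/(\lambda_i-\lambda_j)$ for $i\neq j$. The symmetric part of $\Gamma A^*$ is ${\rm diag}(\mu_i)-\hat B$, so $\Gamma A^*z\cdot z\ge c|z|^2-C|z^\II|^2$. Hence
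\[
-\frac d{dt}\sum_{k\le7}\int\Gamma\pa_x^{k+1}h\cdot\pa_x^kh\le-c\|h_x\|_{H^7}^2+C\|h_x^\II\|_{H^8}^2+C\eta\|h\|_{H^8}^2 .
\]
Adding a small multiple of this functional to $G$, we have in both cases $G\simeq\|h\|_{H^8}^2$ and $G'+c\|h_x\|_{H^7}^2\le C\|h\|_{L^2}^2$. Since $\|h\|_{L^2}^2\le\theta\|h_x\|_{L^2}^2+C_\theta\|h\|_{L^1}^2$ for every $\theta>0$, we get $G'+cG\le C\|h\|_{L^1}^2$.
\end{proof}

In the next lemma, functions take values in $\R^n\otimes H$, where $H$ is a separable real Hilbert space. A \emph{source} is an expression $g+g'_x$ in which $g'$ lies in the second block. Its norm is $\|g\|+\|g'\|$.

\begin{lemma}\label{lem:damped}
There is $c_0>0$ with the following property. Let $0<\gamma\le1$, and let $Y_1,Y_2$ be constant operators on $\R^n\otimes H$ with $\sqrt\gamma(\|Y_1\|+\|Y_2\|)\le c_0$. Put
\[
\mathcal Mw=(\cL+\gamma)w-\gamma Y_1B^*w_x-\gamma B^*Y_2w_x .
\]
If $\eta$ is small in terms of $\gamma$, then for every source in $L^2_{ul}$ the equation $\mathcal Mw=g+g'_x$ has a unique solution on $\Omega$ with $Jw\in L^2_{ul}$. In each of the norms $L^2_{ul}$, $\cY$ and $\cZ$,
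\[
\|Jw\|\le C_\gamma(\|g\|+\|g'\|),
\]
where $C_\gamma$ depends only on $\gamma$ and on the system.
\end{lemma}
By a Neumann series, the lemma remains true if we add to $\mathcal Mw$ a source, linear in $w$, whose norm is a sufficiently small multiple of $\|Jw\|$. We call this a \emph{small perturbation}.

\begin{proof}
First let $Y_1=Y_2=0$ and work in $L^2(\Omega)$. We claim unique solvability and
\begin{equation}\label{eq:L2}
\gamma\|w\|+\sqrt\gamma\|w_x^\II\|\le C'(\|g\|+\sqrt\gamma\|g'\|),
\end{equation}
with $C'$ independent of $\gamma$. Under \HS, multiplication by $A_0w$ gives
\[
\gamma\|w\|^2+\|w_x^\II\|^2\le C''\big(\|g\|\|w\|+(\|g'\|+\eta\|w\|)(\|w_x^\II\|+\eta\|w\|)+\eta\|w\|^2\big).
\]
This implies \eqref{eq:L2} when $\eta\ll\gamma$. Existence follows by the usual parabolic regularization.

Under \HP\ with $u\equiv u^*$, take the Fourier transform in $x$. By \eqref{eq:symbol}, the solution is a causal convolution in $t$ with a kernel of $L^1$ norm $O((\gamma+\xi^2)^{-1})$, which gives \eqref{eq:L2}. The variable part of the coefficients is a source $g'_x$ with $|g'|=O(\eta)|Jw|$, and it is absorbed.

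The terms containing $Y_1$ and $Y_2$ are sources with $g=\gamma Y_1B^*w_x$ and $g'=\gamma B^*Y_2w$. They are absorbed in \eqref{eq:L2} if $c_0$ is small.

Now let $\omega(p)=e^{-\theta|p-p_0|}$, where $p=(t,x)$. The commutator $\mathcal M(\omega w)-\omega\mathcal Mw$ is a source of size $O(\theta)\omega|Jw|$. So for $\theta$ small in terms of $\gamma$, every solution with $Jw\in L^2_{ul}$ satisfies
\[
\|\omega Jw\|_{L^2}\le C_\gamma(\|\omega g\|_{L^2}+\|\omega g'\|_{L^2}).
\]
Taking the supremum or the sum over $p_0\in\mathbb Z^2$ gives the estimates in $L^2_{ul}$ and $\cY$, and uniqueness. Existence follows by truncating the source.

For $\cZ$, differentiate the (regularized) equation up to three times in $(t,x)$. The commutators $\pa_x[\pa^\alpha,T]w$ are sources of size $O(\eta)\sum_{|\alpha'|\le3}|J\pa^{\alpha'}w|$, and they are absorbed.
\end{proof}

The last lemma of this section is needed only for rough data.

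\begin{lemma}\label{lem:layer}
Assume \HP. There is $t_0>0$ such that every $\bar u$ that is uniformly close enough to $u^*$ generates a solution on $(0,t_0]$. For two such data and $0<t\le t_0$,
\[
t^{j/2}\|\pa_x^j(u-w)(t)\|_{L^1}\le C\|\bar u-\bar w\|_{L^1}\ \ (j\le11),\qquad t^{j/2}\|\pa_x^ju_x(t)\|_{L^1}\le C\,TV(\bar u)\ \ (j\le10).
\]
\end{lemma}
\begin{proof}
For $p\in\{1,\infty\}$, put $[g]_p=\sup_{a\ne0}|a|^{-1/2}\|g(\cdot+a)-g\|_{L^p}$ and
\[
\langle g\rangle_{p,k}=\sup_{0<t\le t_0}\sum_{j\le k}t^{j/2}\big(\|\pa_x^jg\|_{L^p}+t^{1/4}[\pa_x^jg]_p\big).
\]
The solution of $z_t-B^*z_{xx}=F_x+F'$ satisfies the Schauder estimate
\[
\langle z\rangle_{p,11}\le C\big(\|z(0)\|_{L^p}+\langle\sqrt tF\rangle_{p,10}+\sqrt{t_0}\langle\sqrt tF'\rangle_{p,10}\big).
\]
To see this, note that the kernel $G(t)$ of $e^{tB^*\pa_x^2}$ is a rescaled Schwartz function, and split the Duhamel integral at $t/2$. On $(0,t/2)$ put all derivatives on $G$. On $(t/2,t)$ put up to ten derivatives on the source, and use
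\[
\|\pa_x^kG(s)*g\|_{L^p}\le Cs^{\frac14-\frac k2}[g]_p\ \ (k\ge1),\qquad\int_0^\infty\min(s^{-3/4},|a|s^{-5/4})\,ds\le C|a|^{1/2}.
\]

Apply this to $z=u-u^*$, with $F=(B(u)-B^*)u_x$ and $F'=-A(u)u_x$. We have $\langle gg'\rangle_{p,10}\le C\langle g\rangle_{\infty,10}\langle g'\rangle_{p,10}$. So on the ball $\langle z\rangle_{\infty,11}\le\varrho$, the Duhamel map has Lipschitz constant $C(\varrho+\sqrt{t_0})$ for both norms $\langle\cdot\rangle_{p,11}$. For small $\varrho$ and $t_0$ it has a unique fixed point in this ball. Comparing the Picard iterates for two data gives the first estimate. Applying it to translates of $\bar u$ gives the second.
\end{proof}

\section{Decomposition into waves}\label{sec:dec}
Let $\sS(a_0,a_1,\dots)=(a_1,a_2,\dots)$ be the shift on the real space $\ell^2$. On $H=(\ell^2)^n$ define
\[
\Sigma={\rm diag}(\Sigma_1,\dots,\Sigma_n),\qquad\Sigma_i=\lambda_i+\nu\sS,\qquad 4\nu<\min_{i\ne j}|\lambda_i-\lambda_j|.
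\]
Let $\pi:H\to\R$ be the sum of the zeroth entries of the $n$ blocks. On $\R^n\otimes H$, the operators $\Sigma$ and $\pi$ commute with $T$, $\cL$ and $J$. For $h\in\R^n$, let $\mathcal Ih\in\R^n\otimes H$ have zeroth entry $(l_ih)r_i$ in block $i$, and no other nonzero entries. Then $\pi\mathcal Ih=h$.

The operator $\lambda_j-\Sigma_i$ is invertible for $j\ne i$, and equals $-\nu\sS$ for $j=i$. Hence $A^*-\Sigma$ is onto, and its kernel is the range of $\mathcal I$. So there is a bounded operator $Z$ with
\begin{equation}\label{eq:Z}
(A^*-\Sigma)Z=I,\qquad\pi Z=0,\qquad Z(A^*-\Sigma)=I-\mathcal I\pi .
\end{equation}
We choose $\gamma$ so that $\sqrt\gamma\|Z\|\le c_0$.

Let $\chi(t)$ be smooth, with $\chi=0$ for $t\le0$ and $\chi=1$ for $t\ge1$. Put $\Phi=\cL(\chi h)$. Define $\bh=(\bh_1,\dots,\bh_n)$ and its defect $\bd$ by
\begin{equation}\label{eq:defh}
\big(\cL+\gamma+\gamma Z(T-A^*)\big)\bh=\mathcal I(\Phi+\gamma\chi h),\qquad\bd=(T-\Sigma)\bh .
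\end{equation}
The operator on the left is a small perturbation of $\mathcal M$ with $Y_1=Z$ and $Y_2=0$. By Lemma \ref{lem:damped}, $\bh$ is well defined up to time $t_*$, and it vanishes for $t\le0$. Set
\[
M_h=\sup_{t\le t_*}\|h(t)\|_{H^8},\qquad N_h=N_h(\tau)=\|\Phi\|_\cY+\|J\bd\|_\cY .
\]

\begin{lemma}\label{lem:ext}
We have $\pi\bh=\chi h$ and $\cL\bh=\mathcal I\Phi-\gamma Z\bd$. Moreover
\begin{gather}
\|J\bh\|_\cZ\le CM_h,\qquad\|\Phi\|_\cY+\|J\bh\|_\cY\le Ce^{C\tau}|h(0)|_1,\label{eq:crude}\\
N_h\le C(\|\Phi\|_\cY+\|\mathcal C\|_\cY)<\infty,\qquad\text{where }\ \mathcal C=\cB(v,\Sigma\bh)-\cB(Tv,\bh).\label{eq:N}
\end{gather}
\end{lemma}
\begin{proof}
Applying $\pi$ to \eqref{eq:defh} gives $(\cL+\gamma)(\pi\bh-\chi h)=0$, so $\pi\bh=\chi h$. By \eqref{eq:Z}, $Z\bd=Z(T-A^*)\bh+\bh-\mathcal I\chi h$, which gives the second identity.

By \eqref{eq:lin}, $\Phi=\chi'h+\chi(\cB(v,h)-\cB(h,v))$. Converting time derivatives into space derivatives shows that $\|\Phi\|_\cZ+\|\chi h\|_\cZ\le CM_h$. Now \eqref{eq:crude} follows from Lemmas \ref{lem:damped} and \ref{lem:energy}(a).

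Apply $T-\Sigma$ to the equation for $\cL\bh$. Use \eqref{eq:comm}, \eqref{eq:Z}, $T\bh=\Sigma\bh+\bd$ and $\Sigma\mathcal I=A^*\mathcal I$ to get
\[
\big(\cL+\gamma+\gamma(T-A^*)Z\big)\bd-\cB(v,\bd)=(T-A^*)\mathcal I\Phi+\mathcal C .
\]
The left side is a small perturbation of $\mathcal M\bd$ with $Y_1=0$ and $Y_2=Z$. The term $(T-A^*)\mathcal I\Phi$ is a source of size $C|\Phi|$. This proves \eqref{eq:N}. The bound is finite because $|\mathcal C|\le C|J\bh|$.
\end{proof}

Next we reduce each block to one $\ell^2$-valued amplitude. Let $\mathfrak A$ be the Hilbert space of real series $c=\sum_{k\ge0}c_k\sS^k$, with $\|c\|^2=\sum(1+k)^4c_k^2$. It is a commutative algebra with bounded multiplication, it acts on $\ell^2$, and
\begin{equation}\label{eq:alg}
\sum_k(1+k)|c_k|\le C_1\|c\|.
\end{equation}
Put $\hat l_i=l_iB^*/\mu_i$. This covector vanishes on the first block, and $\hat l_ir_i=1$.

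\begin{lemma}\label{lem:red}
For each $i$ there are functions $\kappa_i(t,x)\in\mathfrak A$ and $\mathbf R_i(t,x)\in\R^{n+m}\otimes\mathfrak A$, independent of $h$, with
\begin{equation}\label{eq:kappa}
\|\kappa_i+\nu\sS/\mu_i\|_\cZ\le C_1\nu^2,\qquad\|\mathbf R_i\|_\cZ\le C_1,
\end{equation}
and with the following property. Put $\ba_i=\hat l_i\bh_i$, and define $\bs_i,\bp_i,\by_i$ by
\begin{equation}\label{eq:amp}
\pa_t\ba_i+\Sigma_i\pa_x\ba_i=\bs_i,\qquad\pa_x\ba_i=\kappa_i\ba_i+\bp_i,\qquad J\bh_i=\mathbf R_i\ba_i+\by_i .
\end{equation}
Then $\|\bs_i\|_\cY+\|\bp_i\|_\cY+\|\by_i\|_\cY\le CN_h$.
\end{lemma}
\begin{proof}
We drop the index on $\ba,\bs,\bp,\kappa$. Since $\cL\bh=\bh_t+\Sigma\bh_x+\bd_x$, we have $\bs=\hat l_i((\cL\bh)_i-\pa_x\bd_i)$. Only $\bd_x^\II$ occurs here, so $\|\bs\|_\cY\le CN_h$ by Lemma \ref{lem:ext}.

The matrix $I-r_i\hat l_i$ vanishes on the kernel of $A^*-\lambda_i$. So there is a matrix $Z_i$ with $Z_i(A^*-\lambda_i)=I-r_i\hat l_i$. Choose $\beta\le1$ with $\sqrt\beta\|Z_i\|\le c_0$ for all $i$. Put
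\[
E=T-(A^*-B^*\pa_x)-\nu\sS,\qquad\mathcal N=\cL+\beta Z_i(T-\Sigma_i)+\beta r_i\hat l_i .
\]
The operator $E$ is a multiplication of $Jw$ by a coefficient of size $O(\nu)$ in $\cZ$. Also
\[
\mathcal N=\cL+\beta-\beta Z_iB^*\pa_x+\beta Z_iE .
\]
For small $\nu$, Lemma \ref{lem:damped} therefore applies to $\mathcal N$, with a constant $C_1$. From the definitions,
\begin{equation}\label{eq:hi}
\mathcal N\bh_i=\beta r_i\ba+(\cL\bh)_i+\beta Z_i\bd_i,\qquad\mu_i\ba_x=l_i(E\bh_i-\bd_i).
\end{equation}

Let $\br(t,x)\in\R^n\otimes\mathfrak A$ and $\kappa(t,x)\in\mathfrak A$ be arbitrary for the moment. Put $\bp=\ba_x-\kappa\ba$ and $\bq=(T-\Sigma_i)\br-\kappa B\br$. Then $(T-\Sigma_i)(\br\ba)=\bq\ba-B\br\bp$. Writing $\cL=\pa_t+\Sigma_i\pa_x+\pa_x(T-\Sigma_i)$, we find
\begin{align*}
\mathcal N(\br\ba)&=\big[\mathcal N\br-(\kappa B\br)_x+\kappa(\bq-\beta Z_iB\br)\big]\ba+\br\bs+(\bq-\beta Z_iB\br)\bp-(B\br\bp)_x,\\
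E(\br\ba)&=\big[E\br-\kappa(B-B^*)\br\big]\ba-(B-B^*)\br\bp .
\end{align*}
We therefore choose $\br$ and $\kappa$ to solve
\begin{equation}\label{eq:ric}
\mu_i\kappa=l_i\big(E\br-\kappa(B-B^*)\br\big),\qquad\mathcal N\br=\beta r_i+(\kappa B\br)_x-\kappa(\bq-\beta Z_iB\br).
\end{equation}

To solve this system, work on the set $\|J(\br-r_i)\|_\cZ\le1$, $\|\kappa\|_\cZ\le1$. Compute a new $\kappa$ from the first equation. Its size and Lipschitz constant are at most $C_1\nu$. Insert it in the right side of the second equation, and invert $\mathcal N$ by Lemma \ref{lem:damped} with $H=\mathfrak A$. Note that $\mathcal Nr_i-\beta r_i=(Tr_i)_x+\beta Z_iEr_i$ is a source of size at most $C_1\nu$. Hence the new $J(\br-r_i)$ also has size and Lipschitz constant at most $C_1\nu$. For small $\nu$ the map is a contraction. At its fixed point,
\[
\mu_i\kappa=-\nu\sS\,l_i\br+O(\eta)=-\nu\sS+O(\nu^2).
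\]
This gives \eqref{eq:kappa}, with $\mathbf R_i=(\br,\br_x^\II+\kappa\br^\II)$.

Let $\bw=\bh_i-\br\ba$. By \eqref{eq:hi} and \eqref{eq:ric},
\begin{align*}
\mathcal N\bw&=(\cL\bh)_i+\beta Z_i\bd_i-\br\bs-(\bq-\beta Z_iB\br)\bp+(B\br\bp)_x,\\
\mu_i\bp&=l_i\big(E\bw-(B-B^*)\br\bp-\bd_i\big).
\end{align*}
Thus $\|J\bw\|_\cY\le CN_h+C_1\|\bp\|_\cY$ and $\|\bp\|_\cY\le CN_h+C_1\nu\|J\bw\|_\cY$. Both norms are finite by \eqref{eq:crude}. So for small $\nu$ both are at most $CN_h$. Finally, $\by_i=J\bw+(0,\br^\II\bp)$.
\end{proof}

\section{Interaction estimates}\label{sec:int}
The first lemma is the analogue of the length estimate. In it, $\kappa_i(t,x;Y)$ denotes the series $\kappa_i(t,x)$ with $\sS$ replaced by a contraction or a number $Y$.

\begin{lemma}\label{lem:length}
Let $d\in\{1,2\}$, and let $\sS_1,\dots,\sS_d$ be operators of norm at most one on a real Hilbert space. Let $X(t,x_1,\dots,x_d)$ be a locally Lipschitz solution of
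\[
X_t+\sum_\alpha(\lambda_i+\nu\sS_\alpha)X_{x_\alpha}=\bs,\qquad X_{x_\alpha}=\kappa_i(t,x_\alpha;\sS_\alpha)X+\bp_\alpha .
\]
Put $\rho=|X|$, $e=X/\rho$, $\zeta_\alpha=e\cdot\sS_\alpha e$ and $\bn_\alpha=(\sS_\alpha-\zeta_\alpha)e$, all taken to be zero where $X=0$. Then $|\zeta_\alpha|,|\bn_\alpha|\le1$, and
\begin{equation}\label{eq:length}
\rho_t+\sum_\alpha\big((\lambda_i+\nu\zeta_\alpha)\rho\big)_{x_\alpha}+\frac{\nu^2}{2\mu_i}\sum_\alpha\rho|\bn_\alpha|^2\le|\bs|+\nu\sum_\alpha|\bp_\alpha||\bn_\alpha| .
\end{equation}
If $\rho(t,\cdot)$ is integrable, then also
\begin{equation}\label{eq:hardy}
\int\rho\,1_{\{|\zeta_\alpha|\ge1/2\}}\,dx\le C\int(\rho|\bn_\alpha|^2+|\bp_\alpha|)\,dx .
\end{equation}
\end{lemma}
\begin{proof}
The computation is the same in each variable, so take $d=1$. The functions $\rho$ and $\zeta\rho$ are Lipschitz functions of $X$, and their derivatives vanish almost everywhere on $\{X=0\}$. Elsewhere $\bn$ is the projection of $\sS e$ on $e^\perp$, and
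\[
\rho_t+\lambda_i\rho_x+\nu e\cdot\sS X_x=e\cdot\bs,\qquad(\zeta\rho)_x=e\cdot\sS X_x+X_x\cdot\bn .
\]
We have $\sS^k-\zeta^k=\big(\sum_{j<k}\zeta^{k-1-j}\sS^j\big)(\sS-\zeta)$. With \eqref{eq:alg} and \eqref{eq:kappa}, this gives $\kappa_i(\sS)-\kappa_i(\zeta)=\Delta(\sS-\zeta)$ for an operator $\Delta$ with $\|\Delta+\nu/\mu_i\|\le C_1\nu^2$. Therefore
\begin{equation}\label{eq:Xx}
X_x=\rho\,\kappa_i(\zeta)e+\rho\,\Delta\bn+\bp .
\end{equation}
It follows that $X_x\cdot\bn\le-\frac\nu{2\mu_i}\rho|\bn|^2+|\bp||\bn|$, which proves \eqref{eq:length}.

From \eqref{eq:kappa} and \eqref{eq:Xx} we also get
\[
\rho_x=\big(-\nu\zeta/\mu_i+O(\nu^2)\big)\rho+e\cdot\bp,\qquad\rho|\zeta_x|\le2\rho|e_x|\le C_1\nu\rho|\bn|+2|\bp| .
\]
Let $\psi(\zeta)={\rm sgn}(\zeta)(|\zeta|-\frac14)_+^2$. For small $\nu$, the identity $\int(\rho\psi(\zeta))_x\,dx=0$ gives
\[
\int\rho(|\zeta|-\tfrac14)_+^2\le C\int\rho(|\zeta|-\tfrac14)_+|\bn|+C\int|\bp| .
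\]
Young's inequality now gives \eqref{eq:hardy}.
\end{proof}

An \emph{$i$-amplitude} is a Lipschitz function $\ba\in L^1(\Omega;\ell^2)$ that vanishes for $t\le0$ and satisfies the first two equations of \eqref{eq:amp} with $[\ba]:=\|\bs\|_{L^1(\Omega)}+\|\bp\|_{L^1(\Omega)}<\infty$. Then $\Sigma_i\ba$ is also an $i$-amplitude, with $[\Sigma_i\ba]\le C[\ba]$. Integrating \eqref{eq:length} gives
\begin{equation}\label{eq:mass}
\sup_{t<\tau}\|\ba(t)\|_{L^1}\le C[\ba].
\end{equation}

\begin{lemma}\label{lem:area}
Let $\ba$ be an $i$-amplitude and $\bb$ a $j$-amplitude. Then
\[
\|\ba\otimes\bb\|_{L^1(\Omega)}\le C[\ba][\bb]\quad\text{if }i\ne j,\qquad\|\ba\otimes\bb-\bb\otimes\ba\|_{L^1(\Omega)}\le C[\ba][\bb]\quad\text{if }i=j .
\]
\end{lemma}
\begin{proof}
Suppose that $i<j$. By \eqref{eq:length} and \eqref{eq:mass}, the potential $P(t)=\iint_{y<x}|\ba(t,x)||\bb(t,y)|$ satisfies
\[
P'+(\lambda_j-\lambda_i-2\nu)\int|\ba||\bb|\,dx\le g(t),\qquad\int_0^\tau g\le C[\ba][\bb].
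\]
Since $P(0)=0$ and $P\ge0$, the first estimate follows.

Suppose that $i=j$, and consider
\[
F(t,x,y)=\ba(t,x)\otimes\bb(t,y)-\bb(t,x)\otimes\ba(t,y)\in\ell^2\otimes\ell^2 .
\]
It satisfies the system of Lemma \ref{lem:length} with $d=2$, where $\sS_1,\sS_2$ are the shifts in the two factors. By \eqref{eq:mass}, its errors $\bs,\bp_1,\bp_2$ have $L^1$ norm at most $C[\ba][\bb]$. So \eqref{eq:length} and \eqref{eq:hardy} give
\begin{equation}\label{eq:D}
\iiint D\,dx\,dy\,dt\le C[\ba][\bb],\qquad D:=|F|\sum_{\alpha=1,2}\big(|\bn_\alpha|^2+1_{\{|\zeta_\alpha|\ge1/2\}}\big).
\end{equation}

For a square summable sequence $X$ and $|\zeta|\le\frac12$, the inequality $|X|\le|X_0|+|\sS X|$ implies $|X|\le2|X_0|+2|(\sS-\zeta)X|$. Apply this in each factor. Where $|\zeta_1|,|\zeta_2|\le\frac12$, we get
\[
|F|\le4|F_{00}|+4|F|(|\bn_1|+|\bn_2|).
\]
Distinguishing whether or not $|\bn_1|+|\bn_2|\le\frac18$, we obtain $|F|\le8|F_{00}|+128D$ everywhere.

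The entry $F_{00}$ vanishes on the diagonal $x=y$. Hence, on the strip $\Pi=\{|x-y|\le1\}$,
\[
\iint_\Pi|F_{00}|\le\iint_\Pi|F_y|\le\iint_\Pi(C_1\nu|F|+|\bp_2|).
\]
For small $\nu$ the first term on the right is absorbed, and \eqref{eq:D} gives $\int\!\iint_\Pi(|F|+|F_y|)\le C[\ba][\bb]$. We conclude using $|F(t,x,x)|\le\int_x^{x+1}(|F|+|F_y|)\,dy$.
\end{proof}

Let $\bv$, $\bd^v$ and $\bb_i$ be the functions $\bh$, $\bd$ and $\ba_i$ that correspond to $h=v$. Put
\[
\Theta=N_vN_h+M_vN_h+N_vM_h .
\]

\begin{proposition}\label{prop:int}
For $0\le\tau\le t_*$ we have $N_h\le C(|h(0)|_1+\Theta)$.
\end{proposition}
\begin{proof}
Let $W$ be one of the tensors
\[
\bb_i\otimes\ba_j\ \ (i\ne j),\qquad\bb_i\otimes\ba_i-\ba_i\otimes\bb_i,\qquad\Sigma_i\bb_i\otimes\ba_i-\ba_i\otimes\Sigma_i\bb_i .
\]
By Lemmas \ref{lem:red} and \ref{lem:area}, $\|W\|_{L^1}\le CN_vN_h$. By \eqref{eq:amp}, $W_x$ and $W_t$ are bounded operators applied to $W$, plus products of an amplitude with an error $\bs$ or $\bp$. The amplitudes are bounded by $CM_v$ and $CM_h$. Hence $\|W\|_{W^{1,1}(\Omega)}\le C\Theta$. The embedding $W^{1,1}(\square)\subset L^2(\square)$ then gives $\|W\|_\cY\le C\Theta$.

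The same bound holds for
\[
\Sigma_i\bb_i\otimes\ba_i-\bb_i\otimes\Sigma_i\ba_i=(\Sigma_i\bb_i\otimes\ba_i-\ba_i\otimes\Sigma_i\bb_i)+(I\otimes\Sigma_i)(\ba_i\otimes\bb_i-\bb_i\otimes\ba_i).
\]
Now use the third equation of \eqref{eq:amp}. The operator $\mathbf R_i$ commutes with $\Sigma_i$, and it is the same for $v$ and for $h$. The terms containing an error $\by$ have norm at most $C(M_vN_h+N_vM_h)$. Therefore
\begin{equation}\label{eq:tensor}
\|J\bv\otimes J\bh-J\bh\otimes J\bv\|_\cY+\|\Sigma J\bv\otimes J\bh-J\bv\otimes\Sigma J\bh\|_\cY\le C\Theta .
\end{equation}

For $t\ge1$ we have $v=\pi\bv$, $h=\pi\bh$ and $Tv=\pi\Sigma\bv+\pi\bd^v$. So $|\Phi|$ is bounded by a multiple of the first tensor in \eqref{eq:tensor}. Likewise $|\mathcal C|$ is bounded by a multiple of the second, plus $C|J\bd^v||J\bh|$. The region $t\ge1$ thus contributes at most $C\Theta$ to \eqref{eq:N}. The region $t<1$ contributes at most $C|h(0)|_1$, by \eqref{eq:crude} with $\tau=1$.
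\end{proof}

\section{BV bounds and stability estimates}\label{sec:BV}
\begin{proposition}\label{prop:main}
If $\eta$ and $\|v(0)\|_*$ are small, then
\[
N_h(t_*)+\sup_{t\le t_*}\|h(t)\|_*\le C\|h(0)\|_* .
\]
\end{proposition}
\begin{proof}
Take first $h=v$. Since $M_v\le\eta$, Proposition \ref{prop:int} gives $N_v(\tau)\le C|v(0)|_1+CN_v(\tau)^2$. The function $N_v(\tau)$ is finite and continuous, and it vanishes at $\tau=0$. Hence $N_v\le C|v(0)|_1$. For general $h$ it follows that
\begin{equation}\label{eq:Nh}
N_h\le C|h(0)|_1+C|v(0)|_1M_h .
\end{equation}

For $2\le t\le t_*$, the identity $h=\pi\bh$, together with \eqref{eq:amp} and \eqref{eq:mass}, gives
\[
\int_{t-1}^t|h(s)|_1\,ds\le C\sum_i\int_{t-1}^t\big(\|\ba_i(s)\|_{W^{1,1}}+|\by_i(s)|_1\big)\,ds\le CN_h .
\]
By Lemma \ref{lem:energy}(a), $|h(t)|_1\le C(|h(0)|_1+N_h)$ for all $t\le t_*$. By Lemma \ref{lem:energy}(b), $M_h\le C(\|h(0)\|_*+N_h)$. Inserting this in \eqref{eq:Nh} and using the smallness of $|v(0)|_1$ completes the proof.
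\end{proof}

We use the standard local theory \cite{Ka,Se} in the following form. Suppose that $\bar u-u^*\in C_c^\infty$ is uniformly small. Then there is a unique local solution with $u-u^*\in C([0,t];H^s)$ for all $s$, and it depends smoothly on parameters in the data. It can be continued as long as \eqref{eq:eta} holds.

\begin{proposition}\label{prop:global}
Let $\e=1$. There is $\delta_1>0$ such that every $\bar u$ with $\bar u(-\infty)=u^*$ and $\|\bar u_x\|_*\le\delta_1$ generates a global solution. It is unique among solutions with relatively compact range and bounded $u_x,u_{xx}$. For two such data,
\begin{gather*}
\|u_x(t)\|_*\le C\|\bar u_x\|_*,\qquad\|u(t)-w(t)\|_*\le C\|\bar u-\bar w\|_*,\\
\|u(t)-u(s)\|_{L^1}\le C\|\bar u_x\|_*\big(|t-s|+|t-s|^{1/2}\big).
\end{gather*}
\end{proposition}
\begin{proof}
Suppose first that $\bar u-u^*\in C_c^\infty$. As long as \eqref{eq:eta} holds, we have $\|v(t)\|_*\le C\|\bar u_x\|_*$. This follows from Lemma \ref{lem:energy} for $t\le2$, and from Proposition \ref{prop:main} afterwards. Since $\|u-u^*\|_{L^\infty}\le\|v\|_{L^1}$, the inequality \eqref{eq:eta} remains strict if $\delta_1$ is small. So the solution is global.

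For the second estimate we use the homotopy argument of \cite{BB}. Let $u^\theta$ be the solution with datum $\theta\bar u+(1-\theta)\bar w$. Apply Proposition \ref{prop:main} to $h=\pa_\theta u^\theta$ and integrate in $\theta$.

For the third estimate, note that $|u_t|\le C|Jv|$. When $0\le t-s\le1$, Lemma \ref{lem:energy}(a) and the Cauchy--Schwarz inequality give $\int_s^t\|Jv\|_{L^1}\le C\sqrt{t-s}\,|v(s)|_1$. Longer intervals are subdivided.

A general datum is approximated by $u^*+\psi(x/R)(\bar u*\phi_{1/R}-u^*)$ as $R\to\infty$, where $\psi\in C_c^\infty$ equals one near $0$. This multiplies $\|\bar u_x\|_*$ and $\|\bar u-\bar w\|_*$ by at most a fixed constant. A subsequence of the solutions converges locally, with two space derivatives, and the estimates pass to the limit. Uniqueness follows from Lemma \ref{lem:energy}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S}]
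Take $u^*=\bar u(-\infty)$. If $\bar u-\bar w\in L^1$, this is also $\bar w(-\infty)$. After rescaling, the data are convolutions with $\phi$. For every finite measure $g$, the norm $\|g*\phi\|_*$ is at most $C$ times the mass of $g$. Apply Proposition \ref{prop:global} and scale back.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:P}]
After rescaling, Lemma \ref{lem:layer} gives the solution and the estimates up to time $t_0$, including $\|u_t\|_{L^1}\le Ct^{-1/2}$. At $t_1=t_0/2$ it gives
\[
\|u_x(t_1)\|_*\le C\,TV(\bar u),\qquad\|(u-w)(t_1)\|_*\le C\|\bar u-\bar w\|_{L^1}.
\]
Proposition \ref{prop:global} continues the solution and proves \eqref{eq:TV} and \eqref{eq:Lip}. Lemma \ref{lem:layer} also gives $\|u(t_1+s)-u(t_1)\|_*\le Cs$ for small $s>0$. The stability estimate, applied to time translates, yields $\|u_t\|_{L^1}\le C$ for $t\ge t_1$. This proves \eqref{eq:time}.

The solution is unique among those which, after rescaling, lie in the ball of Lemma \ref{lem:layer} on $(0,t_0]$ and in the class of Proposition \ref{prop:global} afterwards.
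\end{proof}

\section{Propagation speed}\label{sec:speed}
We return to general $\e$ and write $\cS^\e_t$ for the flow of \eqref{eq:eps}. A family $w^\e$ is \emph{$\delta$-admissible} if
\[
\|w^\e-u^*\|_{L^\infty}+\|\pa_x[w^\e(\e\,\cdot)]\|_*\le\delta .
\]
Let $\mathcal D(\delta)$ be the set of functions $w$ with $TV(w)+\|w-u^*\|_{L^\infty}\le\delta$. For $w\in\mathcal D(\delta)$, the families $w*\phi_\e$ and $\cS^\e_s(w*\phi_\e)$ are $C\delta$-admissible.

\begin{lemma}\label{lem:speed}
There is $\Lambda>0$ such that the following holds for small $\delta$. If $\delta$-admissible families $w^\e$ and $\tilde w^\e$ converge in $L^1_{loc}$ to $w$ and $\tilde w$ along a sequence $\e\to0$, then
\begin{equation}\label{eq:local}
\limsup_{\e\to0}\int_a^b|\cS_t^\e w^\e-\cS^\e_t\tilde w^\e|\,dx\le C\int_{a-\Lambda t}^{b+\Lambda t}|w-\tilde w|\,dx .
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi\in C_c^\infty$ satisfy $0\le\psi\le1$, $TV(\psi)=2$, and $\psi=1$ near $[a-\Lambda t,b+\Lambda t]$. For small $\e$, the family $w_1^\e=u^*+\psi(w^\e-u^*)$ is $C\delta$-admissible. Define $\tilde w_1^\e$ in the same way. If $\Lambda$ is large, the rescaled form of \eqref{eq:weighted} shows that $\cS_t^\e w^\e-\cS_t^\e w_1^\e\to0$ in $L^2(a,b)$, and similarly for $\tilde w^\e$.

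Since $\|g\|_*\le C(\|g\|_{L^1}+\|g_x\|_*)$, Proposition \ref{prop:global} gives
\[
\|\cS^\e_tw_1^\e-\cS^\e_t\tilde w_1^\e\|_{L^1}\le C(\|w_1^\e-\tilde w_1^\e\|_{L^1}+\e).
\]
Let $\e\to0$, and then let $\psi$ decrease to the indicator function of the interval.
\end{proof}

\section{Vanishing viscosity limit}\label{sec:limit}
We first show that viscous solutions become self-similar. This replaces the construction of a Riemann solver.

\begin{lemma}\label{lem:self}
For every $R>0$, the solutions of Proposition \ref{prop:global} satisfy
\begin{equation}\label{eq:self}
\int_1^\infty\frac1{t^2}\int_{|x|\le Rt}|tu_t+xu_x|\,dx\,dt\le C_R .
\end{equation}
In particular, the function $\xi\mapsto u(t,t\xi)$ converges in $L^1_{loc}$ as $t\to\infty$.
\end{lemma}
\begin{proof}
By Fatou's lemma we may assume that $\bar u-u^*\in C_c^\infty$. Take $h=v$. By Proposition \ref{prop:main}, $\bs_i,\bp_i,\by_i,\bd$ have bounded norms in $L^1$ of the half-plane. For $t\ge1$,
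\[
tu_t+xu_x=\pi(x-t\Sigma)\bv-t\pi\bd .
\]
By \eqref{eq:amp}, it suffices to prove \eqref{eq:self} with $\mathbf g=(x-t\Sigma_i)\ba_i$ in place of $tu_t+xu_x$. Dropping the index on $\ba,\bs,\bp$, we have
\[
\mathbf g_t+\Sigma_i\mathbf g_x=(x-t\Sigma_i)\bs,\qquad\mathbf g_x=\kappa_i\mathbf g+\ba+(x-t\Sigma_i)\bp .
\]

Fix $\tau\ge1$ and apply \eqref{eq:length} to $X=(\mathbf g,\sqrt\tau\,\ba)$. The only error that is not a multiple of $\bs$ or $\bp$ is estimated by
\[
\nu|\ba||\bn|\le\frac{\nu^2}{2\mu_i}|X||\bn|^2+C\frac{|\ba|^2}{|X|}\le\frac{\nu^2}{2\mu_i}|X||\bn|^2+\frac{C|\ba|}{\sqrt\tau}.
\]
Integrate over $D_\tau=\{0<t<\tau,\ |x|\le R\tau+\Lambda(\tau-t)\}$, where $\Lambda\ge|\lambda_i|+\nu$. Using \eqref{eq:mass}, we get
\[
\int_{|x|\le R\tau}|\mathbf g(\tau,x)|\,dx\le C\sqrt\tau+C\iint_{D_\tau}(t+|x|)(|\bs|+|\bp|)\,dx\,dt .
\]
On $D_\tau$ we have $\tau\ge c_R(t+|x|)$. Multiplying by $\tau^{-2}$ and integrating in $\tau$ therefore gives \eqref{eq:self}. The left side of \eqref{eq:self} equals $\int_1^\infty\|\pa_t[u(t,t\,\cdot)]\|_{L^1(-R,R)}\,dt$, which proves the last assertion.
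\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lim}]
Under \HP, replacing $\bar u$ by $\bar u*\phi_\e$ changes the solution by $O(\e)$ in $L^1$, by \eqref{eq:Lip}. So we use mollified data in both cases. Fix $u^*\in K$ and a small $\delta$. We take $\delta_0$ so much smaller that all the data appearing below lie in $\mathcal D(\delta)$.

\emph{Step 1: subsequential limits.} Apply Helly's theorem to a countable subset of $\mathcal D(\delta)$ that is dense in $L^1_{loc}$, and use the time continuity and \eqref{eq:local}. Every sequence $\e\to0$ then has a subsequence along which $\cS_t^\e(w*\phi_\e)$ converges for all $t$ and all $w\in\mathcal D(\delta)$. The limit $\cS_tw$ satisfies the estimates of $(\cS2)$ and the local estimate \eqref{eq:local}. The semigroup property follows by applying \eqref{eq:local} to $\cS_s^\e(w*\phi_\e)$ and $(\cS_sw)*\phi_\e$.

\emph{Step 2: uniqueness of the limit.} Let $\cS$ and $\cS'$ be two such limits. We compare them by the localization argument of \cite{BB}. For Riemann data, $u^\e(t,x)=u(t/\e,x/\e)$ for a fixed solution $u$. So $\cS$ and $\cS'$ agree on Riemann data, by Lemma \ref{lem:self}.

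Next let $TV(w)=\vartheta$ and $w^*=w(-\infty)$. By Proposition \ref{prop:global}, the quantities $\|u^\e-w^*\|_{L^\infty}$, $\|u^\e_x\|_{L^1}$ and $\e\|u^\e_x\|_{L^\infty}$ are $O(\vartheta)$. Hence
\[
u^\e_t+A(w^*)u^\e_x=\e(Bu^\e_x)_x+R^\e,\qquad\|R^\e(t)\|_{L^1}\le C\vartheta^2 .
\]
The first term on the right tends to zero in distributions. So both $\cS_tw$ and $\cS'_tw$ differ from $e^{-tA(w^*)\pa_x}w$ by at most $C\vartheta^2t$ in $L^1$.

Now let $w$ be general and let $\vartheta>0$. Choose finitely many points $x_j$ such that $w$ has variation $\vartheta_j\le\vartheta$ on each of the open intervals between and outside them. On $|x-x_j|\le\Lambda t$, compare $w$ with the Riemann datum $w(x_j\pm)$. By \eqref{eq:local}, these regions contribute $o(t)$ to $\|\cS_tw-\cS'_tw\|_{L^1}$. On the rest of each interval, compare $w$ with its restriction to that interval, extended by constants. This contributes at most $C\vartheta_j^2t$. Since $\sum\vartheta_j^2\le\vartheta\,TV(w)$ and $\vartheta$ is arbitrary,
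\[
\|\cS_tw-\cS_t'w\|_{L^1}=o(t)\qquad\text{as }t\to0 .
\]
The Lipschitz curve $s\mapsto\cS_{t-s}\cS'_s\bar u$ therefore has zero right derivative everywhere. So $\cS_t\bar u=\cS'_t\bar u$. This proves $(\cS1)$ and $(\cS2)$.

\emph{Step 3: proof of $(\cS4)$.} We use two uniqueness theorems. Consider a weak solution of a strictly hyperbolic system that is continuous in time with values in $L^1$ up to a constant, and that has sufficiently small total variation. It is a trajectory of the semigroup of \cite{BB} in each of the following cases:
\begin{enumerate}
\item[(i)] all its approximate jumps satisfy Liu's condition \cite{BDL};
\item[(ii)] the fields are genuinely nonlinear or linearly degenerate, and it satisfies the entropy inequality for a strictly convex entropy \cite{BG}.
\end{enumerate}
By finite propagation speed we may assume that $\bar u-u^*$ has compact support. Since $\e\|u_x^\e\|_{L^1}\to0$, the limit is a weak solution in the conservative case. Under the assumptions of $(\cS4)$ it also satisfies the entropy inequality, so (ii) applies.

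\emph{Step 4: proof of $(\cS3)$.} We verify (i). Let $(u^-,u^+,\sigma)$ be an approximate jump of a trajectory. By the Rankine--Hugoniot relation, $\sigma$ is close to some $\lambda_i$. By Step 2, $\cS$ commutes with translations and dilations. Blowing up at the jump point and using \eqref{eq:local}, we see that the travelling jump is itself the trajectory with Riemann datum $(u^-,u^+)$.

Let $u$ be the solution for $\e=1$ with this datum mollified. By \eqref{eq:self} with $R>|\sigma|+1$, there are times $t_k\to\infty$ at which $\int_{|x|\le Rt_k}|u_t+xu_x/t_k|\,dx\to0$. Choose $\theta_k\to0$ slowly, with $\theta_kt_k\to\infty$. Then there are points $x_k^-<x_k^+$ within distance $\theta_kt_k$ of $\sigma t_k$ at which $u\to u^\pm$ and $u_x\to0$. Since $(f(u)-\sigma u-Bu_x)_x=-(u_t+\sigma u_x)$, we obtain at time $t_k$
\begin{equation}\label{eq:profile}
B(u)u_x=f(u)-f(u^-)-\sigma(u-u^-)+o(1)\qquad\text{uniformly for }|x-\sigma t_k|\le2\theta_kt_k .
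\end{equation}

We now use the centre manifold reduction of \cite{MP} for the exact equation in \eqref{eq:profile}. The matrix $(B^*)^{-1}(A^*-\lambda_i)$ has the simple eigenvalue $0$, since $\mu_i>0$. By \HP\ it has no other imaginary eigenvalue. So there is a locally invariant curve through $u^-$, depending smoothly on $(u^-,\sigma)$, that contains every complete orbit staying near $u^*$.

Parametrize this curve by $s=l_i(u-u^-)$, with the sign of $l_i$ chosen so that $s^+=l_i(u^+-u^-)>0$. On the curve the equation is $s'=s\,\psi(s;u^-,\sigma)$. Here $\pa_\sigma\psi<0$, because this derivative equals $-1/\mu_i$ at the base point. The zero $\sigma(s)$ of $\psi(s;u^-,\cdot)$ is the speed of the shock joining $u^-$ to the point of the Hugoniot curve with parameter $s$.

Let $0<s_0<s^+$, and let $x_k$ be the first point after $x_k^-$ at which $l_i(u(t_k,\cdot)-u^-)=s_0$. By \eqref{eq:profile}, a subsequence of $u(t_k,x_k+\cdot)$ converges in $C^1_{loc}$ to a complete orbit near $u^*$. This orbit has $s=s_0$ and $s'\ge0$ at the origin. Hence $\psi(s_0;u^-,\sigma)\ge0$, that is, $\sigma\le\sigma(s_0)$. This is Liu's condition.
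\end{proof}

\end{document}
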